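\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\kk}{\mathsf{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\wA}{\widetilde{A}}
\newcommand{\xra}{\xrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cha}{char}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{chunk}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
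\numberwithin{equation}{theorem}

\title{Normal surface singularities are not rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rigid singularity, normal surface, canonical module, doubling, K\"ahler differentials}
\subjclass[2020]{Primary 14B07. Secondary 13D10, 13H10, 13N05, 14J17}

\begin{document}

\begin{abstract}
We prove that every singular point of a normal surface over an algebraically closed field, of any characteristic, has a non-trivial first order deformation. This settles the surface case of the rigidity conjecture. Moreover, the space of first order deformations has dimension at least $2t-2$, where $t$ is the Cohen--Macaulay type, and at least $e-1$ if the point is Gorenstein of multiplicity $e$. Both bounds are attained. They follow from an exact formula that involves an Artinian Gorenstein \emph{doubling} of a general hyperplane section.
\end{abstract}

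\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the deformation theory of normal surface singularities. Throughout, $\kk$ is an algebraically closed field of arbitrary characteristic, and a \emph{normal surface germ} is a two-dimensional normal domain $R=Q/I$, where $Q=\kk[[x_1,\dots,x_n]]$ and $I\subseteq(x_1,\dots,x_n)^2$. The deformations of $R$ over the dual numbers are classified by
\[
T^1_R=\Coker\bigl(\Hom_R(R^n,R)\to\Hom_R(I/I^2,R)\bigr),
\]
where the map is induced by the Jacobian matrix. The germ is \emph{rigid} if all its deformations are trivial or, equivalently, if $T^1_R=0$. For a point of a normal algebraic or complex analytic surface, completion preserves normality and does not change $T^1$, so this setting covers those cases too.

Rigid normal singularities exist in every dimension at least three, by Schlessinger \cite{Sch71}. It has long been an open problem whether one exists in dimension two. The \emph{rigidity conjecture}, as formulated by Greuel, Lossen, and Shustin \cite[Section II.1]{GLS07} and in the survey \cite{Gre20}, predicts that none does. Our goal is to prove this. Theorem \ref{nonrigid} gives the following:

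\begin{maintheorem}
Let $R$ be a normal surface germ that is not regular, with embedding dimension $n$, multiplicity $e$, and Cohen--Macaulay type $t$. Then $R$ is not rigid. More precisely,
\[
\dim_\kk T^1_R\ \geq\
\begin{cases}
2t-2\geq 2&\text{if $R$ is not Gorenstein,}\\
2e-n\geq e-1\geq 1&\text{if $R$ is Gorenstein.}
\end{cases}
\]
\end{maintheorem}

One construction in the proof resembles the device that Macias Marques, Veliche, and Weyman \cite{MVW22} use to describe Artinian Gorenstein algebras. One embeds the canonical module of a one-dimensional Cohen--Macaulay ring $A$ as an ideal, and obtains a \emph{doubling}
\[
0\to\omega_A\to A\to B\to 0 .
\]
In \cite{MVW22} the ring $A$ is used to understand $B$. We go in the other direction. We take $A=R/xR$ to be a general hyperplane section, and choose a doubling that comes from a canonical ideal $J$ of $R$. Then $T^1_R$ measures how far $J$ times the module of differentials is from being reflexive. Modulo $x$, the size of the reflexive hull is determined by the length of $B$ and a discriminant. The module itself is confined to a lattice over the normalization of $A$. The two sizes differ unless $R$ is regular.

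The computation applies to any reflexive module of rank one. From Corollary \ref{never reflexive} we get:

\begin{proposition*}
Let $R$ be a normal surface germ that is not regular, $\Omega$ its module of differentials, and $M$ a reflexive $R$-module of rank one. Then the natural map $\Omega\otimes_RM\to(\Omega\otimes_RM)^{**}$ is not surjective.
\end{proposition*}

Non-rigidity was known for several classes of normal surface singularities. It is clear for smoothable ones, which include complete intersections and, by Artin \cite{Art74}, rational singularities. There are, however, many non-smoothable ones; see Mumford \cite{Mum73} and Pinkham \cite{Pin74}. Over the complex numbers, $T^1$ has been studied for graded singularities in \cite{Pin74,Wah87}, and lower estimates in the Gorenstein case go back to Yau \cite{Yau81}. The essential new case of the Main Theorem is that of arbitrary non-Gorenstein singularities. We do not claim that the first order deformations we find extend over a reduced base. The conjecture in \cite{GLS07} also has parts in dimensions zero and one, which we do not address.

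In Section \ref{sec doubling} we construct compatible doublings of $R$ and $A$ and attach a number to them. In Section \ref{sec deformations} we recall the description of the dual of $T^1_R$ as a cotorsion module. In Section \ref{sec sections} we choose the hyperplane section. Section \ref{sec structure} contains the length formula, which is the heart of the paper. In Section \ref{sec nonrigid} we deduce the Main Theorem and discuss its sharpness. The Appendix contains the discriminant computation.

\section{Doubling}
\label{sec doubling}

From now on, $(R,\fm)$ is a normal surface germ with fraction field $L$, and $n$, $e$, $t$ are its embedding dimension, multiplicity, and type. We write $\lambda(-)$ for length, $\mu(-)$ for the minimal number of generators, and $(-)^*$ for $\Hom_R(-,R)$.

In this section, $x\in\fm$ is a non-zero element such that $A=R/xR$ is reduced. Let $\fp_1,\dots,\fp_r$ be the minimal primes of $xR$. We denote the normalization and the total ring of fractions of $A$ by
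\[
\wA=\prod_{i=1}^r\kk[[u_i]]\qquad\text{and}\qquad K=\prod_{i=1}^r\kk((u_i)),
\]
and set $\delta=\lambda(\wA/A)$. The $i$th factor of $K$ is the residue field of $\fp_i$. As $\delta$ is finite, every non-zerodivisor $a$ of $A$ satisfies
\begin{equation}
\label{same colength}
\lambda(A/aA)=\lambda(\wA/a\wA).
\end{equation}

\begin{chunk}
\label{canonical}
We use the following facts; see \cite[Sections 1.4, 3.3, and 3.5]{BH93}. The ring $R$ is Cohen--Macaulay, and a non-zero finitely generated $R$-module is reflexive if and only if it has depth two. The canonical module $\omega_R$ is reflexive of rank one, and
\[
\mu(\omega_R)=t,\qquad \Hom_R(\omega_R,\omega_R)=R,\qquad \omega_R/x\omega_R\cong\omega_A .
\]
If $F$ is reflexive, then $\Ext^i_R(F,\omega_R)=0$ for $i>0$. If $C$ has finite length, then $\Ext^2_R(C,\omega_R)$ is isomorphic to the Matlis dual $C^\vee$.
\end{chunk}

\begin{definition}
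Let $M$ be a reflexive $R$-module of rank one. An \emph{adapted ideal} for $M$ is an ideal $J\subseteq\fm$ such that $J\cong M$ and $J\not\subseteq\fp_i$ for $1\leq i\leq r$.
\end{definition}

\begin{lemma}
\label{adapted}
Every reflexive $R$-module $M$ of rank one has an adapted ideal. If $J$ is one, then $x$ is regular on $R/J$, the ring $B=A/JA$ is Artinian, and there is an exact sequence
\[
0\to M/xM\to A\to B\to 0 .
\]
\end{lemma}

\begin{proof}
Set $\Sigma=R\setminus\bigcup_i\fp_i$. The ring $\Sigma^{-1}R$ is a semilocal Dedekind domain, so there is an isomorphism $\Sigma^{-1}M\to\Sigma^{-1}R$. After multiplication by a suitable element of $\Sigma\cap\fm$, it maps $M$ into $\fm$. The image of $M$ is an adapted ideal.

Let $J$ be any adapted ideal. As $J$ and $R$ have depth two, $R/J$ has positive depth. Its associated primes are therefore height one primes containing $J$. None of them is a $\fp_i$, so none contains $x$. Thus $x$ is regular on the one-dimensional ring $R/J$. It follows that $B$ is Artinian and that $0\to J\to R\to R/J\to0$ remains exact modulo $x$.
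\end{proof}

For $M=\omega_R$ the sequence in Lemma \ref{adapted} reads $0\to\omega_A\to A\to B\to0$. The ring $B$ is then Gorenstein by \cite[Proposition 3.3.18]{BH93}, and it is obtained from $A$ by doubling in the sense of \cite[Section 2]{MVW22}. We will compare its length with the colength of $J$ in the normalization.

\begin{lemma}
\label{defect}
Let $J$ be an adapted ideal for $M$, let $B=A/JA$, and set
\[
\kappa=\lambda(\wA/J\wA)-\lambda(B).
\]
There is an element $\eta\in J$ with $\eta\wA=J\wA$. For any such element,
\[
\kappa=\lambda(A/\eta A)-\lambda(B)\geq\mu(M)-1 .
\]
\end{lemma}

\begin{proof}
For each $i$, the image of $J$ in $\kk[[u_i]]$ is non-zero. The elements of $J$ whose image does not have the least possible order form a proper $\kk$-subspace of $J$. Since $\kk$ is infinite, we can choose $\eta$ outside these $r$ subspaces, and then $\eta\wA=J\wA$.

Such an $\eta$ is a non-zerodivisor on $A$, so \eqref{same colength} gives the equality. Hence $\kappa=\lambda(JA/\eta A)$. The ideal $JA\cong M/xM$ needs $\mu(M)$ generators, so $JA/\eta A$ needs at least $\mu(M)-1$.
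\end{proof}

\begin{remark}
For $M=\omega_R$, the number $\kappa$ is the \emph{canonical degree} of $A$ studied by Ghezzi, Goto, Hong, and Vasconcelos \cite{GGHV17}, and the inequality $\kappa\geq t-1$ can be found there.
\end{remark}

\section{First order deformations}
\label{sec deformations}

In this section we express $T^1_R$ in terms of a canonical ideal.

\begin{chunk}
\label{differentials}
Let $\Omega$ be the universally finite module of differentials of $R$ over $\kk$. It is the cokernel of the Jacobian map
\[
I/I^2\to R^n=R\,dx_1\oplus\dots\oplus R\,dx_n .
\]
For every prime $\fp\neq\fm$ the ring $R_\fp$ is regular. Since $\kk$ is perfect, the Jacobian criterion shows that $\Omega_\fp$ is free of rank two; see \cite[Sections 11--14]{Kun86}. We denote by $W$ the image of $\Omega$ in $\Omega\otimes_RL$. Thus $W_\fp=\Omega_\fp$ for all $\fp\neq\fm$.
\end{chunk}

\begin{chunk}
\label{cotorsion}
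For a reflexive module $M$ of rank one, define the \emph{cotorsion module}
\[
C(M)=\Coker\bigl(\Omega\otimes_RM\to(\Omega\otimes_RM)^{**}\bigr).
\]
It has finite length, because $\Omega$ and $M$ are locally free away from $\fm$. If $J$ is an ideal isomorphic to $M$, then the multiplication map $\Omega\otimes_RJ\to JW$ is surjective with torsion kernel. Hence
\[
C(M)\cong(JW)^{**}/JW .
\]
Here and below, reflexive hulls are taken inside $\Omega\otimes_RL$.
\end{chunk}

The following duality is known. It is used, for instance, in the work of Behnke and Kn\"orrer \cite{BK87} on rational singularities. We give a proof in our setting.

\begin{proposition}
\label{duality}
There is an isomorphism of $R$-modules $T^1_R\cong C(\omega_R)^\vee$.
\end{proposition}

\begin{proof}
Let $N$ be the image of $I/I^2$ in $R^n$. Both $I/I^2$ and $N$ have rank $n-2$, so the kernel of $I/I^2\to N$ is torsion. Therefore $T^1_R$ is the cokernel of the restriction map $(R^n)^*\to N^*$.

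Let $J$ be an ideal isomorphic to $\omega_R$, and let $N'$ be the kernel of the surjection $J^n\to JW$ induced by $R^n\to W$. The natural map $N\otimes_RJ\to N'$ is an isomorphism at every prime $\fp\neq\fm$, because $\Omega_\fp$ is free. Its kernel and cokernel thus have finite length. As $J$ has depth two, we get
\[
\Hom_R(N',J)\cong\Hom_R(N\otimes_RJ,J)\cong\Hom_R\bigl(N,\Hom_R(J,J)\bigr)=N^*.
\]
These isomorphisms identify the restriction map $\Hom_R(J^n,J)\to\Hom_R(N',J)$ with $(R^n)^*\to N^*$. Since $\Ext^1_R(J^n,J)=0$, it follows that $T^1_R\cong\Ext^1_R(JW,J)$.

Now apply $\Hom_R(-,J)$ to the exact sequence
\[
0\to JW\to(JW)^{**}\to C(\omega_R)\to0 .
\]
By \ref{canonical}, this gives $\Ext^1_R(JW,J)\cong\Ext^2_R(C(\omega_R),J)\cong C(\omega_R)^\vee$.
\end{proof}

\section{General hyperplane sections}
\label{sec sections}

In this section, $V$ is the $\kk$-vector space of linear forms in $x_1,\dots,x_n$. The next result is a form of the classical fact that a general hyperplane through a point is not a limit of tangent hyperplanes; compare L\^e and Teissier \cite{LT81}. The proof uses the Nash modification and works in every characteristic.

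\begin{proposition}
\label{section}
For every $x$ in a non-empty Zariski open subset of $V$, the ring $A=R/xR$ is reduced of dimension one, and there is $y\in V$ with the following properties, in the notation of Section \ref{sec doubling}.
\begin{enumerate}[$(a)$]
\item The equality $y\wA=\fm\wA$ holds.
\item The elements $dx$ and $dy$ form a basis of the $K$-module $\Omega\otimes_RK$.
\item The image of $\Omega$ in $\Omega\otimes_RK$ is contained in $\wA\,dx\oplus\wA\,dy$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $U=\Spec R\setminus\{\fm\}$, and let $G$ be the Grassmannian of rank two quotients of $V$. By \ref{differentials}, the surjection $V\otimes_\kk R\to\Omega$ given by $v\otimes1\mapsto dv$ defines a morphism $U\to G$. Let $Y$ be the closure of its graph in $\Spec R\times_\kk G$. Then $Y$ is integral, and the morphism $Y\to\Spec R$ is projective and an isomorphism over $U$. In particular $\dim Y\leq2$, and the closed fiber $E\subseteq G$ has dimension at most one.

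Let $\mathcal G$ be the pullback to $Y$ of the tautological quotient bundle. Every $v\in V$ gives a section $s_v$ of $\mathcal G$, and these sections generate $\mathcal G$. Over $U$ the bundle $\mathcal G$ is $\Omega$, and $s_v=dv$.

For a closed point $z\in E$, the forms $v$ with $s_v(z)=0$ make up a subspace of dimension $n-2$. The union of these subspaces is the image of a vector bundle of rank $n-2$ over $E$, so its closure in $V$ has dimension at most $n-1$. Let $x$ be any form outside this closure. The zero locus of $s_x$ is closed in $Y$ and does not meet $E$. Since $Y$ is proper over the local scheme $\Spec R$, this locus is empty.

It follows that $dx\notin\fp\Omega_\fp$ for every $\fp\in U$. Hence $x\neq0$, and $x\notin\fp_i^2R_{\fp_i}$ for every minimal prime $\fp_i$ of $xR$. Thus $A$ is generically reduced. Being Cohen--Macaulay, it is reduced.

The morphism $\Spec\kk[[u_i]]\to\Spec R$ sends the generic point to $\fp_i\in U$. By the valuative criterion of properness it lifts to $Y$. Pulling back $\mathcal G$ gives a free $\kk[[u_i]]$-module $G_i$ of rank two with
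\[
G_i\subseteq G_i\otimes_{\kk[[u_i]]}\kk((u_i))=\Omega\otimes_R\kk((u_i)).
\]
It is generated by $dx_1,\dots,dx_n$, so it contains the image of $\Omega$. Since $s_x$ has no zeros, $dx\notin u_iG_i$.

The map $V\to G_i/u_iG_i$ is surjective. Therefore, the forms $y$ for which $dx,dy$ is not a basis of $G_i$ make up a proper subspace of $V$. So do the forms that do not generate the ideal $\fm\,\kk[[u_i]]$. Any $y$ outside these $2r$ subspaces satisfies (a), (b), and (c).
\end{proof}

\section{Structure of the cotorsion modules}
\label{sec structure}

In this section we compute the length of $C(M)/xC(M)$.

\begin{setup}
\label{setup}
Choose $x$ and $y$ as in Proposition \ref{section}, and keep the notation of Section \ref{sec doubling}. Let $M$ be a reflexive $R$-module of rank one and $J$ an adapted ideal for $M$. Let $B$, $\kappa$, and $\eta$ be as in Lemma \ref{defect}. Set
\[
\rho=\sum_{i=1}^r\ord_{u_i}\Bigl(\frac{dy}{du_i}\Bigr).
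\]
This is a non-negative integer; its finiteness is part of Proposition \ref{ramification}.

By Proposition \ref{section}(b) and Nakayama's Lemma, $dx,dy$ is a basis of each $\Omega_{\fp_i}$, hence of $\Omega\otimes_RL$. Consider the following submodules of $\Omega\otimes_RL$:
\[
P=R\,dx\oplus R\,dy,\qquad F=(JW)^{**},\qquad D=W^{**}.
\]
They fit into two chains
\begin{equation}
\label{chains}
\eta P\subseteq JW\subseteq F\subseteq D\qquad\text{and}\qquad \eta P\subseteq P\subseteq D .
\end{equation}
Since $\eta\notin\fp_i$, all these modules have the same localization at $\fp_i$, namely $\Omega_{\fp_i}$. In particular, there is a natural map
\[
D\to D\otimes_RK=\Omega\otimes_RK=K\,dx\oplus K\,dy .
\]
We write $[H]$ for the image of a submodule $H$ of $D$ under this map. Finally, set
\[
\Lambda=\wA\,\eta\,dx\oplus\wA\,\eta\,dy .
\]
Proposition \ref{section}(c) and the equality $J\wA=\eta\wA$ give $[JW]\subseteq\Lambda$. We put
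\[
\varepsilon=\lambda\bigl(\Lambda/[JW]\bigr).
\]
\end{setup}

\begin{theorem}
\label{formula}
In the situation of Setup \ref{setup}, one has
\[
\lambda\bigl(C(M)/xC(M)\bigr)=2\kappa+\rho+\varepsilon .
\]
Moreover, $\kappa\geq\mu(M)-1$ and $\varepsilon\geq\max\{0,\,2e-n\mu(M)\}$.
\end{theorem}

We prove the theorem after the next two propositions. They measure $[F]$ and $[JW]$ against their common submodule $[\eta P]=A\,\eta\,dx\oplus A\,\eta\,dy$.

\begin{proposition}
\label{hull}
In the situation of Setup \ref{setup}, the natural map $F/xF\to[F]$ is an isomorphism, and
\[
\lambda\bigl([F]/[\eta P]\bigr)=2\delta+\rho+2\kappa .
\]
\end{proposition}

\begin{proof}
The module $F$ has depth two, so $F/xF$ is a torsion-free $A$-module. It therefore embeds in $(F/xF)\otimes_AK=\Omega\otimes_RK$. This proves the first assertion.

We use the Euler characteristic $\chi(H)=\lambda(H/xH)-\lambda(0:_Hx)$ recalled in \ref{euler}. It is defined for all quotients of modules in the chains \eqref{chains}, since these quotients vanish at every $\fp_i$. By additivity,
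\begin{equation}
\label{additivity}
\chi(F/\eta P)=\chi(D/P)+\chi(P/\eta P)-\chi(D/F).
\end{equation}
We compute the four terms. By \ref{euler}, $\chi(H)$ depends only on the lengths of the localizations of $H$ at height one primes. At such a prime $\fp$ we have $D_\fp=\Omega_\fp\cong R_\fp^2$ and $F_\fp=J\Omega_\fp$.

First, $(D/P)_\fp=(\Omega/(R\,dx+R\,dy))_\fp$. Proposition \ref{ramification} thus gives
\[
\chi(D/P)=2\delta+\rho .
\]
Second, $P/\eta P\cong(R/\eta R)^2$, and $\eta,x$ is a regular sequence. Hence
\[
\chi(P/\eta P)=2\lambda(A/\eta A).
\]
Third, $(D/F)_\fp\cong(R/J)_\fp^2$, and $x$ is regular on $R/J$ by Lemma \ref{adapted}. Hence
\[
\chi(D/F)=2\chi(R/J)=2\lambda(B).
\]
Fourth, the map $\eta P/x\eta P\to F/xF$ is the inclusion of $A\,\eta\,dx\oplus A\,\eta\,dy$ in $[F]$. As it is injective and $x$ is regular on $F$, the Snake Lemma shows that $x$ is regular on $F/\eta P$. Hence
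\[
\chi(F/\eta P)=\lambda\bigl([F]/[\eta P]\bigr).
\]
Substitute these values in \eqref{additivity}, and use the equality $\kappa=\lambda(A/\eta A)-\lambda(B)$ from Lemma \ref{defect}.
\end{proof}

\begin{proposition}
\label{lattice}
In the situation of Setup \ref{setup}, one has
\[
\lambda\bigl([JW]/[\eta P]\bigr)=2\delta-\varepsilon
\qquad\text{and}\qquad
\varepsilon\geq2e-n\mu(M).
\]
\end{proposition}

\begin{proof}
We have $[\eta P]\subseteq[JW]\subseteq\Lambda$ and $\Lambda/[\eta P]\cong(\wA/A)^2$. This gives the equality.

By Proposition \ref{section}(a), the pair $x,y$ is a system of parameters of $R$. Together with \eqref{same colength}, the same statement gives
\[
\lambda(\wA/\fm\wA)=\lambda(\wA/y\wA)=\lambda\bigl(R/(x,y)\bigr)\geq e .
\]
Thus the $\kk$-vector space $\Lambda/\fm\Lambda$ has dimension at least $2e$. The $R$-module $JW$ is generated by $n\mu(M)$ elements, so its image in $\Lambda/\fm\Lambda$ has dimension at most $n\mu(M)$. The inequality follows.
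\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
By \ref{cotorsion} and the first assertion of Proposition \ref{hull},
\[
C(M)/xC(M)\cong F/(JW+xF)\cong[F]/[JW].
\]
By Propositions \ref{hull} and \ref{lattice}, this module has length
\[
(2\delta+\rho+2\kappa)-(2\delta-\varepsilon)=2\kappa+\rho+\varepsilon .
\]
The bound on $\kappa$ is Lemma \ref{defect}. The bound on $\varepsilon$ follows from Proposition \ref{lattice} and the fact that $\varepsilon$ is a length.
\end{proof}

\begin{corollary}
\label{never reflexive}
Let $R$ be a normal surface germ and $M$ a reflexive $R$-module of rank one.
\begin{enumerate}[$(a)$]
\item If $M$ is not free, then $\lambda(C(M))\geq2\mu(M)-2\geq2$.
\item If $M$ is free, then $\lambda(C(M))\geq2e-n\geq e-1$.
\end{enumerate}
In particular, $C(M)\neq0$ unless $R$ is regular.
\end{corollary}

\begin{proof}
The three summands in Theorem \ref{formula} are non-negative. In case (a) we have $\mu(M)\geq2$, and we use the bound on $\kappa$. In case (b) we have $\mu(M)=1$, and we use the bound on $\varepsilon$ together with Abhyankar's inequality $n\leq e+1$ for two-dimensional Cohen--Macaulay local rings \cite{Abh67}. Finally, if $R$ is not regular, then $n\geq3$, and hence $e\geq2$.
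\end{proof}

\section{Non-rigidity of normal surface singularities}
\label{sec nonrigid}

We now take $M=\omega_R$, so that $B$ is an Artinian Gorenstein doubling of $A$.

\begin{theorem}
\label{nonrigid}
Let $R$ be a normal surface germ. In the situation of Setup \ref{setup} with $M=\omega_R$, one has
\[
\dim_\kk\bigl(0:_{T^1_R}x\bigr)=2\bigl(\lambda(\wA/J\wA)-\lambda(B)\bigr)+\rho+\varepsilon .
\]
Consequently, the following assertions hold.
\begin{enumerate}[$(a)$]
\item If $R$ is not Gorenstein, then $\dim_\kk T^1_R\geq2t-2\geq2$.
\item If $R$ is Gorenstein, then $\dim_\kk T^1_R\geq2e-n\geq e-1$.
\item If $R$ is rigid, then $R$ is regular.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{duality}, the module $(0:_{T^1_R}x)$ is the Matlis dual of $C(\omega_R)/xC(\omega_R)$. The equality thus follows from Theorem \ref{formula}. Proposition \ref{duality} also gives $\dim_\kk T^1_R=\lambda(C(\omega_R))$. Since $\mu(\omega_R)=t$, and $\omega_R$ is free exactly when $R$ is Gorenstein, the remaining assertions follow from Corollary \ref{never reflexive}.
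\end{proof}

\begin{corollary}
A normal surface germ $R$ satisfies $\dim_\kk T^1_R=1$ if and only if $\cha\kk\neq2$ and $R\cong\kk[[x_1,x_2,x_3]]/(x_1^2+x_2^2+x_3^2)$.
\end{corollary}

\begin{proof}
Assume $\dim_\kk T^1_R=1$. Then $R$ is not regular, and Theorem \ref{nonrigid} shows that it is Gorenstein with $e=2$ and $n=3$. Thus $I=(f)$, and $T^1_R\cong Q/(f,\partial_1f,\partial_2f,\partial_3f)$. This ring has length one if and only if the Hessian matrix of $f$ at the origin is invertible. In characteristic two that matrix is alternating of size three, hence singular. In all other characteristics the formal Morse Lemma gives the stated equation. The converse follows from the same description of $T^1_R$.
\end{proof}

In particular, the bound in Theorem \ref{nonrigid}(b) is attained. The following known examples, over $\kk=\mathbb C$, show the limits of the theorem. They are not used in any proof.

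\begin{example}
The cone over the rational normal curve of degree $e\geq3$ has type $t=e-1$, and $\dim_\kk T^1_R=2e-4$; see \cite{Pin74}. Hence the bound in Theorem \ref{nonrigid}(a) is attained for every $t\geq2$.
\end{example}

\begin{example}
Let $R$ be the completed cone over a non-hyperelliptic curve of genus $g\geq3$, embedded by a complete linear system of sufficiently large degree $e$. By \cite{Mum73}, all first order deformations of $R$ come from deformations of the curve together with its line bundle, so $\dim_\kk T^1_R=4g-3$. Thus the Gorenstein hypothesis in Theorem \ref{nonrigid}(b) cannot be dropped.
\end{example}

\begin{example}
The union of two planes in four-space that meet in a point is rigid, and so is every isolated quotient singularity of dimension at least three; see \cite{Sch71,Sch73}. Hence both normality and the dimension are essential in Theorem \ref{nonrigid}(c).
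\end{example}

\section{Appendix}

Here we recall two standard tools and prove the ramification formula used in Proposition \ref{hull}. The elements $x$ and $y$ are those of Proposition \ref{section}.

\begin{chunk}
\label{euler}
Let $H$ be a finitely generated $R$-module with $H_{\fp_i}=0$ for $1\leq i\leq r$. Then $H/xH$ and $(0:_Hx)$ have finite length, and we set
\[
\chi(H)=\lambda(H/xH)-\lambda(0:_Hx).
\]
The function $\chi$ is additive on short exact sequences, and
\[
\chi(H)=\sum_{\fp}\lambda_{R_\fp}(H_\fp)\cdot\lambda\bigl(R/(\fp+xR)\bigr),
\]
where $\fp$ runs over the height one primes in the support of $H$; see \cite[Appendix A.2]{Ful98}.
\end{chunk}

\begin{chunk}
\label{differents}
Let $S$ be a regular local ring and $S'$ a finite free $S$-algebra that is generically \'etale. Set
\[
Z(S'/S)=\Coker\bigl(S'\to\Hom_S(S',S)\bigr),
\]
where $a$ is sent to the functional $b\mapsto\Tr(ab)$. If $\fp$ is a prime of $S'$ such that $S'_\fp$ is a discrete valuation ring, then $Z(S'/S)_\fp$ and $(\Omega_{S'/S})_\fp$ have the same length.

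Indeed, these lengths are the orders at $\fp$ of the Dedekind different and of the K\"ahler different, respectively. The two differents agree for flat local complete intersections; see \cite[Section 10]{Kun86}. The algebra $S'$ is such a complete intersection at $\fp$, because $S$ and $S'_\fp$ are regular.
\end{chunk}

Over $\mathbb C$, the next statement is the familiar formula for the intersection number of a polar curve with a hyperplane; compare \cite{BG80}.

\begin{proposition}
\label{ramification}
The number $\rho=\sum_i\ord_{u_i}(dy/du_i)$ is finite, and
\[
\chi\bigl(\Omega/(R\,dx+R\,dy)\bigr)=2\delta+\rho .
\]
\end{proposition}

\begin{proof}
Set $S=\kk[[x,y]]$ and $S_0=S/xS=\kk[[y]]$. By Proposition \ref{section}(a), the pair $x,y$ is a system of parameters of the Cohen--Macaulay ring $R$. Hence $R$ is a finite free $S$-algebra, and $A$ is a finite free $S_0$-algebra. We have $\Omega_{R/S}=\Omega/(R\,dx+R\,dy)$, and this module vanishes at each $\fp_i$ by Proposition \ref{section}(b). Therefore $R$ is generically \'etale over $S$, and $K$ is \'etale over $\kk((y))$. In particular, the module
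\[
\Omega_{\wA/S_0}\cong\prod_{i=1}^r\kk[[u_i]]/(dy/du_i)
\]
has finite length, and this length is $\rho$.

Put $Z=Z(R/S)$. By \ref{differents}, the modules $Z$ and $\Omega_{R/S}$ have the same length at every height one prime of $R$. Thus $\chi(\Omega_{R/S})=\chi(Z)$ by \ref{euler}.

The trace commutes with base change. Hence the injective map $R\to\Hom_S(R,S)$ reduces modulo $x$ to the corresponding map $A\to\Hom_{S_0}(A,S_0)$. The latter is also injective, because the trace form of $K$ over $\kk((y))$ is non-degenerate. By the Snake Lemma, $x$ is regular on $Z$ and $Z/xZ\cong Z(A/S_0)$.

For an $S_0$-lattice $H$ in $K$, let $H^\dagger=\{a\in K\mid\Tr(aH)\subseteq S_0\}$ be the dual lattice. Then $Z(A/S_0)\cong A^\dagger/A$, and
\[
A\subseteq\wA\subseteq\wA^\dagger\subseteq A^\dagger .
\]
The first inclusion has colength $\delta$. So does the third, by duality of lattices over the discrete valuation ring $S_0$. The second has colength $\lambda(\Omega_{\wA/S_0})=\rho$, by \ref{differents}. We conclude that $\chi(Z)=\lambda(A^\dagger/A)=2\delta+\rho$.
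\end{proof}

\end{document}
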